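\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}

\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\D{\mathbb{D}}
\def\B{\mathbf}
\def\Ham{\operatorname{Ham}}
\def\Id{\operatorname{Id}}
\def\dist{\operatorname{dist}}
\def\b{\beta}
\def\g{\gamma}
\def\s{\sigma}
\def\e{\varepsilon}
\def\f{\varphi}
\def\o{\omega}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem*{q*}{Question}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\begin{document}

\title[Braids, Hofer's metric and $L^p$-metrics]{Braids, Hofer's metric and $L^p$-metrics on groups of area-preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hofer's metric on the group of area-preserving diffeomorphisms of the disc is, up to a universal constant, a scaling limit of conjugation-invariant word metrics on braid groups. In fact, the braid traced by many equidistributed points recovers a diffeomorphism up to a Hofer-small error. As a consequence, every Hofer-continuous homogeneous quasi-morphism of the disc or the sphere, including that of Entov and Polterovich, is a limit of Gambaudo-Ghys quasi-morphisms. We also prove that on every compact oriented surface Hofer's norm is at most $C(\|f\|_1^{2/3}+\|f\|_1)$, where $\|f\|_1$ is the $L^1$-norm. Hence all these quasi-morphisms are controlled by the hydrodynamic metric.
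\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Hofer's metric and the $L^p$-metric}

Let $\Sigma$ be a compact connected oriented Riemannian surface with area form $\o$. Denote by $\Ham(\Sigma)$ the group of time-one maps of smooth Hamiltonians $\{H_t\}_{t\in[0,1]}$ with compact support in the interior of $\Sigma$. For $f\in\Ham(\Sigma)$ and $1\leq p<\infty$ set
$$
\|f\|_H:=\inf\int_0^1\max_\Sigma|H_t|\,dt,\qquad
\|f\|_p:=\inf\int_0^1\Big(\int_\Sigma|\nabla H_t|^p\,\o\Big)^{\frac1p}dt,
$$
where the infima are taken over all Hamiltonians generating $f$. The first norm is Hofer's norm \cite{Ho,LM}, up to a factor between $\frac12$ and $1$. It defines a bi-invariant metric $\B d_H$. The second defines the right-invariant $L^p$-metric, which for $p=2$ is the metric of ideal hydrodynamics.

These metrics have been studied by different methods. Lower bounds for Hofer's metric come from holomorphic curves and Floer theory. Lower bounds for the $L^p$-metric come from the braids traced by finitely many points \cite{B,BS2,BMS}. For $p>2$ the Sobolev inequality gives $\|f\|_H\leq C\|f\|_p$. For $p\leq2$ that argument fails, as Brandenbursky and Shelukhin point out in \cite{BS1}. In this paper we show that braids see all of Hofer's geometry of the disc, and that the $L^p$-metric controls Hofer's metric for every $p\geq 1$.

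\subsection{Quasi-morphisms on $\Ham(\Sigma)$}

A real function $\Psi$ on a group is a \emph{quasi-morphism} if its defect $D_\Psi:=\sup|\Psi(fg)-\Psi(f)-\Psi(g)|$ is finite. It is \emph{homogeneous} if $\Psi(f^m)=m\Psi(f)$ for all $m\in\B Z$. The homogenization $\widetilde\Psi(f):=\lim\Psi(f^m)/m$ satisfies $|\widetilde\Psi-\Psi|\leq D_\Psi$ and $D_{\widetilde\Psi}\leq 2D_\Psi$. Homogeneous quasi-morphisms are conjugation-invariant and additive on commuting elements. Two large families are known on $\Ham(\Sigma)$.

\subsubsection{Gambaudo-Ghys construction}

Let $\D\subset\B R^2$ be the open disc of area one centered at the origin, with coordinates $(a,b)$ and $\o=da\wedge db$. Put $\cD:=\Ham(\overline\D)$. This is the group of all compactly supported area-preserving diffeomorphisms of $\D$, and it is contractible.

A \emph{configuration} is a set of $k$ points. It is \emph{generic} if the abscissas of its points are distinct. Listing the points from left to right identifies the generic configurations with a convex set. So a path of configurations with generic endpoints defines an element of the braid group $\B B_k$, namely the braid whose diagram is the projection of the path to the $a$-axis. Let $f\in\cD$, and suppose that $x$ and $f(x)$ are generic. Denote by $\g(f;x)\in\B B_k$ the braid of $t\mapsto f_t(x)$, where $\{f_t\}$ is any isotopy from $\Id$ to $f$. Then
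\begin{equation}\label{eq:cocycle}
\g(fg;x)=\g(f;g(x))\,\g(g;x).
\end{equation}
For a homogeneous quasi-morphism $q$ on $\B B_k$ set
$$
\Phi_q(f):=\int_{\D^k}q(\g(f;x))\,dx .
$$
This is a quasi-morphism of defect at most $D_q$. Its homogenization $\widetilde\Phi_q$ is a \emph{Gambaudo-Ghys quasi-morphism} \cite{GG2}. Closing the trajectories to a pure braid by straight segments, as in \cite{GG2,B}, changes $\Phi_q$ by a bounded amount and does not change $\widetilde\Phi_q$.

We identify $\D$ with the complement of a point $\infty$ in the round sphere $\B S^2$ of area one, using the azimuthal equal-area projection. The same formula then defines $\widetilde\Phi_q$ on $\Ham(\B S^2)$ for a homogeneous quasi-morphism $q$ on the spherical braid group $\B B_k(\B S^2)$. Here $\g(f;x)$ is defined up to a central element of order at most two, which $q$ does not see.

Brandenbursky \cite{B} proved that $|\widetilde\Phi_q(f)|\leq C\|f\|_p$ on $\cD$. This was extended to the sphere in \cite{BS2} and to all surfaces in \cite{BMS}.

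\subsubsection{Floer-theoretic constructions}

Entov and Polterovich \cite{EP} used spectral invariants to construct a Calabi quasi-morphism on $\Ham(\B S^2)$. Infinitely many more arise from the Floer homology of Lagrangian links \cite{CGHMSS,PS1}. All of them are Lipschitz with respect to Hofer's metric. In contrast, Khanevsky \cite{Kh} showed that many Gambaudo-Ghys quasi-morphisms are not even Hofer-continuous.

\subsection{Main results}

Let $\s_1,\ldots,\s_{k-1}$ be the Artin generators of $\B B_k$. A \emph{layer} is a product $\s_{i_1}^{\pm1}\cdots\s_{i_m}^{\pm1}$ in which any two indices differ by at least $2$. Denote by $|\b|_k$ the least number of conjugates of layers whose product is $\b$. Thus one step consists of simultaneous half-twists along any family of disjoint arcs.

Let $\mu_x:=\frac1k\sum_{p\in x}\delta_p$. A sequence $(x^k)$ of configurations in $\D$, where $x^k$ has $k$ points, is \emph{equidistributed} if $\mu_{x^k}$ converges weakly to the area measure. It is \emph{admissible} for $f\in\cD$ if, in addition, all $x^k$ and $f(x^k)$ are generic. For example, the initial segments of a sequence of independent uniform random points are almost surely admissible.

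Let $\widehat\cD$ be the completion of $(\cD,\B d_H)$. It is a group with a bi-invariant metric.

\begin{thm*}\label{T:real}
There exist homomorphisms $\rho_k\colon\B B_k\to\widehat\cD$ and a constant $C$ with the following properties.\\
\textbf{1.} $\|\rho_k(\b)\|_H\leq C|\b|_k/k$ for all $k\geq 2$ and $\b\in\B B_k$.\\
\textbf{2.} For every $f\in\cD$ and every sequence $(x^k)$ admissible for $f$,
$$\lim_{k\to\infty}\rho_k\big(\g(f;x^k)\big)=f .$$
\end{thm*}

Our next theorem describes Hofer's norm in purely combinatorial terms.

\begin{thm*}\label{T:metric}
There exists $C\geq1$ such that for every $f\in\cD$ and every sequence $(x^k)$ admissible for $f$,
$$
C^{-1}\|f\|_H\leq\liminf_{k\to\infty}\frac{|\g(f;x^k)|_k}{k}\leq\limsup_{k\to\infty}\frac{|\g(f;x^k)|_k}{k}\leq C\|f\|_H .
$$
\end{thm*}

\begin{rem*}
Relations between braids and Hofer's metric go back to questions of Le Roux \cite{LR}. Alves and Meiwes \cite{AM} proved that braids of periodic orbits persist under Hofer-small perturbations. Morabito \cite{Mo} bounded Hofer's norm from below in terms of the braid of a family of invariant circles. Both results use Floer homology and require periodic orbits or invariant circles. Theorem \ref{T:metric} applies to every $f$, gives bounds in both directions, and has an elementary proof.
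\end{rem*}

\begin{thm*}\label{T:L1}
For every compact connected oriented Riemannian surface $\Sigma$ there exists $C$ such that, for all $f\in\Ham(\Sigma)$,
$$\|f\|_H\leq C\big(\|f\|_1^{2/3}+\|f\|_1\big).$$
\end{thm*}

\begin{rem*}
The exponent $\frac23$ is optimal. A disc of radius $r$ can be displaced by a diffeomorphism with $\|f\|_1=O(r^3)$, while $\|f\|_H\geq cr^2$ by the energy-capacity inequality \cite{LM}. The $L^1$-norm of $\nabla H$ does not bound $\max|H|$, so the theorem cannot be proved by estimating the Hofer length of a given path.
\end{rem*}

\subsection{Applications}

The first application characterizes Hofer-continuous quasi-morphisms of the disc in terms of braid groups.

\begin{thm*}\label{T:qm}
\textbf{1.} A homogeneous quasi-morphism $\Psi$ on $\cD$ is Hofer-continuous if and only if there exist a constant $C$ and homogeneous quasi-morphisms $q_k$ on $\B B_k$ such that
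$$
D_{q_k}\leq C,\qquad |q_k(\b)|\leq C|\b|_k/k,\qquad \Psi(f)=\lim_{k\to\infty}\widetilde\Phi_{q_k}(f)
$$
for all $\b\in\B B_k$ and $f\in\cD$.\\
\textbf{2.} Let $\Psi$ be a Hofer-continuous homogeneous quasi-morphism on $\Ham(\B S^2)$. Then there exist homogeneous quasi-morphisms $q_k$ on $\B B_k(\B S^2)$ such that $D_{q_k}\leq D_\Psi$ and $\widetilde\Phi_{q_k}\to\Psi$ pointwise.
\end{thm*}

\begin{cor*}
The Entov-Polterovich quasi-morphism and the homogenized link spectral invariants on $\Ham(\B S^2)$ are pointwise limits of Gambaudo-Ghys quasi-morphisms with uniformly bounded defects.
\end{cor*}

Theorem \ref{T:real} applies to other invariants as well. Let $I$ be any conjugation-invariant Hofer-Lipschitz function on $\cD$, extended to $\widehat\cD$ by continuity. Then $I(f)=\lim I(\rho_k(\g(f;x^k)))$. So $I(f)$ is determined by the conjugacy classes of the braids $\g(f;x^k)$.

The second application is the Floer-theoretic counterpart of \cite[Theorem 2]{B}. It is proven together with Theorem \ref{T:qm}.

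\begin{cor*}
Let $\Psi$ be a Hofer-continuous homogeneous quasi-morphism on $\Ham(\Sigma)$ and let $p\geq1$. Then $|\Psi(f)|\leq C\|f\|_p$ for some $C$ and all $f$.
\end{cor*}

More generally, Theorem \ref{T:L1} turns every large-scale lower bound for Hofer's metric into a lower bound for all $L^p$-metrics. For instance, Polterovich's theorem on the Hofer diameter of $\Ham(\B S^2)$ \cite{P} now implies that its $L^2$-diameter is infinite, which is the main result of \cite{BS2}. Likewise, the theorem of Polterovich and Shelukhin on the space of equators \cite{PS2} implies its $L^p$-version from \cite{BS3}.

Our method uses the bi-invariance of Hofer's metric, and it leaves the following open.

\begin{q*}
Is every homogeneous quasi-morphism on $\cD$ a pointwise limit of Gambaudo-Ghys quasi-morphisms?
\end{q*}

\section{Proofs}

The letter $C$ denotes constants which may change from line to line. We use three standard properties of Hofer's norm.
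\begin{itemize}
\item If $H$ and $H'$ generate $f$ and $f'$, then $\B d_H(f,f')\leq\int_0^1\max|H_t-H'_t|\,dt$.
\item Replacing one factor $g$ of a product by $\psi g\psi^{-1}$ moves the product by at most $2\|\psi\|_H$.
\item Let $g_i$ be generated by Hamiltonians supported in pairwise disjoint open sets. Then $\|\prod g_i\|_H$ is at most the largest of the norms of the $g_i$, each computed in its own open set. This follows by reparametrizing time.
\end{itemize}

\begin{lem}\label{L:unif}
Let $(x^k)$ be equidistributed and let $M>0$. Consider all functions $g$ on $\D$ such that $|g|\leq M$ and, for some line $l$ depending on $g$, the function $g$ is smooth off $l$ with $|\nabla g|\leq M/\dist(\cdot,l)$. Then $\int g\,d(\o-\mu_{x^k})\to0$ uniformly in $g$.
\end{lem}

\begin{proof}
Let $\chi$ be a function of $\dist(\cdot,l)$ with values in $[0,1]$, equal to $0$ within distance $\e$ of $l$ and to $1$ beyond distance $2\e$. For fixed $\e$ the functions $\chi g$ and $\chi$ are uniformly bounded and uniformly Lipschitz. Weak convergence is uniform on such families. Hence the integrals of $\chi g$ against $\o-\mu_{x^k}$ tend to zero uniformly, and the integral of $(1-\chi)g$ against either measure is $O(\e)$ for large $k$.
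\end{proof}

\subsection{Proof of Theorem \ref{T:real}}

The idea is to inflate $k$ marked points into discs which fill almost all of $\D$. A diffeomorphism is then squeezed into the thin walls between these discs, and in the limit only its braid survives. The decomposition into discs is the two-dimensional case of the polarizations of Biran \cite{Bi} and Opshtein \cite{Op}. Ishida \cite{I} also realized braids by motions of discs, in order to prove that the Gambaudo-Ghys construction is injective.

\subsubsection*{Step 1: the angle cocycle}

For $\f\in\cD$ and distinct $w,p\in\D$, let $\Theta_\f(w,p)$ be the total change of $\frac1{2\pi}\arg(\f_t(w)-\f_t(p))$ along an isotopy from $\Id$ to $\f$. If the generating vector field is $\Lambda$-Lipschitz, then
\begin{equation}\label{eq:theta}
|\Theta_\f|\leq\Lambda,\qquad|\nabla\Theta_\f(w,p)|\leq C(\Lambda)/|w-p| .
\end{equation}
For a configuration $x$ define a function on $\D\setminus x$ by
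$$
\cK(\f,x)(w):=\int\Theta_\f(w,p)\,d(\o-\mu_x)(p).
$$
Its first term is the action of $w$, by the computation which identifies the Calabi invariant with the average linking number \cite{GG1}. Since the maps preserve area,
\begin{equation}\label{eq:K}
\cK(\f\psi,x)=\cK(\f,\psi(x))\circ\psi+\cK(\psi,x).
\end{equation}

Let $\vartheta_p:=\frac1{2\pi}d\arg(w-p)$, a $1$-form in the variable $w$. By symmetry $\int_\D\vartheta_p\,dp=A\vartheta_0$, where $A=\pi|w|^2$. Set
$$\kappa_x:=A\vartheta_0-\frac1k\sum_{p\in x}\vartheta_p .$$
Then $d\kappa_x=\o$ on $\D\setminus x$. From $d_w\Theta_\f(\cdot,p)=\f^*\vartheta_{\f(p)}-\vartheta_p$ we get
\begin{equation}\label{eq:dK}
d\cK(\f,x)=\f^*\kappa_{\f(x)}-\kappa_x .
\end{equation}
If $\f(x)=x$, then $\cK(\f,x)$ vanishes near $\partial\D$. Indeed, take a smaller concentric disc containing $x$ and the support of the isotopy, and let $w$ lie outside it. On that disc $\Theta_\f(w,\cdot)=\alpha\circ\f-\alpha$, where $\alpha$ is a branch of $\frac1{2\pi}\arg(w-\cdot)$. Outside it $\Theta_\f(w,\cdot)=0$. Both $\o$ and $\mu_x$ are $\f$-invariant, so the integral is zero.

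\subsubsection*{Step 2: a Liouville form}

For each $k$ choose $\lceil k/2\rceil$ \emph{centers} in $\D$ with distinct abscissas, which equidistribute as $k\to\infty$. Choose $0<\delta\leq k^{-2}$ such that $10\sqrt\delta$ is smaller than the differences of these abscissas and the distances from the centers to $\partial\D$. Replace each center $c$ by the two points $c\pm(\delta,0)$, except that the rightmost center is kept as a single point if $k$ is odd. We obtain an equidistributed sequence of generic configurations $z=z^k=\{z_1,\ldots,z_k\}$, listed from left to right. Let $U_j$ be the disc of radius $2\delta$ about the $j$-th center.

Put $A_i:=\pi|w-z_i|^2$. We construct a smooth function $F$ on $\overline\D$ such that $\lambda:=\kappa_z+dF$ satisfies
\begin{equation}\label{eq:model}
\lambda=(A-1)\vartheta_0\ \text{ near }\partial\D,\qquad\lambda=\big(A_i-\tfrac1k\big)\vartheta_{z_i}\ \text{ near }z_i .
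\end{equation}
Near $\partial\D$ take $F=\frac1{2\pi k}\sum_i\arg(1-z_i/w)$, in complex notation. We have $\int_\D\arg(1-p/w)\,dp=0$ for $w\in\partial\D$. So by Lemma \ref{L:unif} this function tends to zero uniformly on $\partial\D$ as $k\to\infty$. Near $z_i$ the form $(A_i-\frac1k)\vartheta_{z_i}-\kappa_z$ is smooth and closed, and we take its primitive vanishing at $z_i$. Cutting off these functions in sufficiently small neighborhoods, we get
\begin{equation}\label{eq:F}
|F|\leq\tfrac1k\ \text{ on each }U_j,\qquad\lim_{k\to\infty}\max|F|=0 .
\end{equation}

Define a vector field $Z$ on $\D\setminus z$ by $i_Z\o=\lambda$, and let $L_t$ be the flow of $-Z$. By \eqref{eq:model}, the field $-Z$ equals $(1-A)\partial_A$ near $\partial\D$ and $(\frac1k-A_i)\partial_{A_i}$ near $z_i$. Hence for all $t\geq0$ we get embeddings
$$L_t\colon\D\setminus z\to\D\setminus z,\qquad L_t^*\o=e^{-t}\o .$$

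Let $\Delta$ be the open disc of area $\frac1k$ centered at the origin. It carries the model field $(\frac1k-A)\partial_A$. The germ of the translation taking $0$ to $z_i$ extends along the flows to an area-preserving embedding $j_i\colon\Delta\to\D$, which takes the model field to $-Z$. These embeddings have disjoint images. A point misses the image of $L_t$ exactly when its $Z$-trajectory reaches $z$ within time $t$. So the complement of this image is the union of the \emph{bubbles} $j_i(\Delta_t)$, where $\Delta_t\subset\Delta$ is the closed concentric disc of area $(1-e^{-t})/k$.

\subsubsection*{Step 3: the homomorphism}

Let $\cD_z$ be the group of all $\f\in\cD$ which permute $z$ and are translations near each $z_i$. For $\f\in\cD_z$ with $\f(z_i)=z_{\pi(i)}$ define
$$
E_t(\f):=\begin{cases}L_t\circ\f\circ L_t^{-1}&\text{on }L_t(\D\setminus z),\\ j_{\pi(i)}\circ j_i^{-1}&\text{on }j_i(\Delta_t).\end{cases}
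$$
Since $\f j_i=j_{\pi(i)}$ near $0$, the first formula agrees with $j_{\pi(i)}j_i^{-1}$ near the boundary of the $i$-th bubble. Thus $E_t\colon\cD_z\to\cD$ is a homomorphism, $E_t(\f)$ is smooth in $t\geq 0$, and $E_0(\f)=\f$.

Set $h_\f:=\cK(\f,z)+F\circ\f-F$. By \eqref{eq:dK} we have $dh_\f=\f^*\lambda-\lambda$. The function $h_\f$ vanishes near $\partial\D$, and by \eqref{eq:model} it is constant near each $z_i$.

The path $t\mapsto E_t(\f)$ is generated by the vector field which equals $(L_t)_*(\f_*Z-Z)$ on the image of $L_t$ and vanishes on the bubbles. Since $i_{\f_*Z-Z}\,\o=-d(h_\f\circ\f^{-1})$, its Hamiltonian is, up to sign,
$$e^{-t}\,h_\f\circ\f^{-1}\circ L_t^{-1},$$
extended by constants to the bubbles. So the path has finite Hofer length. The limit $E(\f):=\lim_{t\to\infty}E_t(\f)$ defines a homomorphism $E\colon\cD_z\to\widehat\cD$, and
\begin{equation}\label{eq:main}
\B d_H(E(\f),\f)\leq\sup|h_\f|\leq\sup|\cK(\f,z)|+\max|F\circ\f-F| .
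\end{equation}

\begin{lem}\label{L:kernel}
If $\f\in\cD_z$ is smoothly isotopic to $\Id$ relative to a neighborhood of $z\cup\partial\D$, then $E(\f)=\Id$.
\end{lem}

\begin{proof}
By Moser's argument on $\D\setminus z$, we may take the isotopy $\{\f_s\}$ to be area-preserving. It is generated by a Hamiltonian $H_s$ which is constant near each $z_i$. The isotopy $s\mapsto E_t(\f_s)$ is generated by $e^{-t}H_s\circ L_t^{-1}$, extended by constants to the bubbles. Hence $\|E_t(\f)\|_H=O(e^{-t})$.
\end{proof}

Call an isotopy \emph{rigid} at a configuration if it consists of translations near each point of that configuration. Translations are generated by affine functions, and these can be cut off. So every $\b\in\B B_k$ is traced by an isotopy which is rigid at $z$ and ends at some $\f_\b\in\cD_z$.

The mapping class group of the disc with $k$ holes is the framed braid group, and rigid isotopies have zero framing. Therefore $\f_\b$ is unique up to isotopy relative to a neighborhood of $z\cup\partial\D$. By Lemma \ref{L:kernel},
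$$\rho_k(\b):=E(\f_\b)$$
is a well-defined homomorphism.

\subsubsection*{Step 4: proof of part 1}

Every layer is conjugate to a layer of the form $\b=\prod_j\s_{2j-1}^{\epsilon_j}$ with $\epsilon_j\in\{0,\pm1\}$. By bi-invariance it suffices to prove $\|\rho_k(\b)\|_H\leq C/k$ for such $\b$.

Fix a half-twist in the disc of radius $2$ which is rigid at $(\pm1,0)$. Realize $\s_{2j-1}^{\pm1}$ by a copy of it, or of its inverse, scaled to $U_j$. The resulting $\f=\f_\b$ satisfies $\|\f\|_H\leq C\delta^2$. Its vector field has a universal Lipschitz constant, so $|\Theta_\f|\leq C$. Its isotopy moves points by at most $4\delta$, so $|\Theta_\f(w,p)|\leq C\sqrt\delta$ whenever $|w-p|\geq\sqrt\delta$. A disc of radius $\sqrt\delta$ contains at most two points of $z$. Hence
$$\sup|\cK(\f,z)|\leq C\big(\tfrac1k+\sqrt\delta\big)\leq C/k .$$
Moreover $|F\circ\f-F|\leq2/k$ by \eqref{eq:F}. Part \textbf{1} now follows from \eqref{eq:main}.

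\subsubsection*{Step 5: proof of part 2}

We drop the index $k$. The symbol $o(1)$ refers to $k\to\infty$.

\begin{lem}\label{L:close}
Let $x$ be an equidistributed sequence of generic configurations. Then there are $u_x\in\cD$ such that $u_x(z)=x$ and
$$\|u_x\|_H=o(1),\qquad\sup|\cK(u_x,z)|=o(1).$$
Moreover, $u_x$ is the end of an isotopy which is rigid at $z$ and moves $z$ through generic configurations.
\end{lem}

\begin{proof}
First consider two equidistributed sequences $v,v'$, where $v'$ is obtained from $v$ by moving the points along distinct vertical lines $a=a_i$. Fix a bump function $\chi$ which is supported in $(-1,1)$ and equals $1$ near $0$. For small $r>0$ let $u_t$ be the flow of
$$H=\sum_ic_i\,(a-a_i)\,\chi\Big(\frac{a-a_i}r\Big)\,\psi_i(b).$$
Here $\psi_i$ is a cut-off function equal to $1$ near the $i$-th segment, and $c_i$ is chosen so that $u:=u_1$ moves $v_i$ to $v_i'$. The isotopy is rigid at $v$, and $\|u\|_H\to0$ as $r\to0$. It preserves each line $a=a_i$ and each of the disjoint strips $|a-a_i|<r$.

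Let $\theta$ be a bounded branch of $\frac1{2\pi}\arg$ on the complement of the vertical axis, extended by zero to the axis. Fix $w\notin v$. The identity
$$\Theta_u(w,p)=\theta(u(w)-u(p))-\theta(w-p)$$
holds for all $p$, except for those in the strip containing $w$ or, if there is no such strip, on the vertical line through $w$. This exceptional set has area $O(r)$ and contains at most one point $v_i$ of $v$.

For that point $|\Theta_u(w,v_i)|\leq\frac12$, because the line $a=a_i$ is invariant. On the whole strip $\Theta_u$ has a bound independent of $r$. Indeed, the flow does not depend on $r$ in the coordinates $((a-a_i)/r,b)$, and this change of coordinates preserves quadrants. Choosing $r$ small enough for each $k$, we obtain, uniformly in $w$,
$$
\cK(u,v)(w)=\int\theta(u(w)-p)\,d(\o-\mu_{v'})(p)-\int\theta(w-p)\,d(\o-\mu_v)(p)+O\big(\tfrac1k\big).
$$
By Lemma \ref{L:unif} this is $o(1)$ uniformly. The same argument applies to motions along distinct horizontal lines.

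Now list $x$ from left to right. The abscissas of $x$ and of $z$ converge to the same distribution, whose support is an interval. So the abscissas of $x_i$ and $z_i$ differ by $o(1)$, uniformly in $i$. Choose distinct numbers $b_i$ such that both these abscissas give points of $\D$ at height $b_i$. For all but $o(k)$ indices we can take $b_i$ within $\frac1k$ of the ordinate of $z_i$. For the remaining indices take $b_i$ near $0$.

Move $z_i$ vertically to height $b_i$, then horizontally to the abscissa of $x_i$, and then vertically to $x_i$. The order of the abscissas never changes, and the two intermediate sequences are equidistributed. Compose the three corresponding maps and use \eqref{eq:K}.
\end{proof}

Let $\{f_t\}$ be an isotopy from $\Id$ to $f$, generated by $H_t$. Let $x$ be admissible for $f$ and put $y:=f(x)$. Write $x_i(t)=f_t(x_i)$, and let $R_{i,t}$ be the difference between $H_t$ and its first order Taylor polynomial at $x_i(t)$. Set
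$$H'_t(w):=H_t(w)-\sum_i\chi\big(|w-x_i(t)|/r\big)R_{i,t}(w),$$
where $r\leq\frac1k$ is so small that the terms of the sum have disjoint supports in $\D$.

The flow of $H'$ is rigid at $x$ and moves $x$ exactly as $f_t$ does. Its time-one map $f'$ satisfies $\B d_H(f',f)=O(r^2)$. The second derivatives of $H'$ are bounded independently of $k$ and $r$. So \eqref{eq:theta} and Lemma \ref{L:unif} give $\sup|\cK(f',x)|=o(1)$.

The map $\f:=u_y^{-1}f'u_x$ is the end of an isotopy which is rigid at $z$ and traces $\g(f;x)$. Hence $\rho_k(\g(f;x))=E(\f)$. By Lemma \ref{L:close} and \eqref{eq:K} we have $\B d_H(\f,f)=o(1)$ and $\sup|\cK(\f,z)|=o(1)$. Now \eqref{eq:main} and \eqref{eq:F} give $\B d_H(E(\f),f)=o(1)$.
\qed

\subsection{Proof of Theorem \ref{T:metric}}

The lower bound follows from the two parts of Theorem \ref{T:real}. For the upper bound, let $N(f)$ be the supremum of $\limsup|\g(f;x^k)|_k/k$ over all sequences admissible for $f$.

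A small perturbation of $x^k$ does not change $\g(f;x^k)$. So we may assume that finitely many further genericity conditions hold. In particular, \eqref{eq:cocycle} gives
$$N(fg)\leq N(f)+N(g).$$
We shall bound $N$ by means of a fine partition of unity, in the spirit of Buhovsky and Ostrover \cite{BO}. Below, configurations are allowed to move in the whole plane.

\begin{lem}\label{L:slide}
Let $x$ be a generic configuration with distinct ordinates. Move each point horizontally by at most $\delta$ and then vertically, ending at a generic configuration. The resulting braid is a product of at most $k$ layers. If every closed vertical band of width $\delta$ contains at most $m$ points of $x$, then it is a product of at most $16m$ layers.
\end{lem}

\begin{proof}
The vertical motion creates no crossings. Configurations with one point on each of $k$ given horizontal lines form a convex set. So we may replace the horizontal motion by any other one with the same final order. A round of disjoint transpositions of neighbors is then realized by a layer. The odd-even transposition sort produces any permutation of $n$ consecutive positions in $n$ rounds \cite[Section 5.3.4]{Kn}. This proves the first claim.

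A point changes order only with points whose abscissas are within $2\delta$ of its own. So its position in the order changes by at most $d:=4m$. Cut the list of positions into blocks of length $2d$. At each cut the numbers of points crossing in the two directions are equal, and all these points lie within $d$ positions of the cut. We exchange them, at all cuts simultaneously, in $2d$ rounds. The remaining permutation preserves the blocks and takes another $2d$ rounds.
\end{proof}

Call an isotopy $\{\f_t\}$ starting at $\Id$ \emph{small} if every map $\f_t-\Id$ is $\frac12$-Lipschitz. For a small isotopy, the path $\f_t(x)$ lies in the convex set of labelled configurations
$$\big\{(p_1,\ldots,p_k):|(p_i-p_j)-(x_i-x_j)|\leq\tfrac12|x_i-x_j|\text{ for all }i,j\big\}.$$
So does the motion from $x$ to $\f_1(x)$ which is first horizontal and then vertical. Hence Lemma \ref{L:slide} applies to $\g(\f_1;x)$. Every $f\in\cD$ is a product of ends of small isotopies, and therefore
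\begin{equation}\label{eq:uniform}
\g(f;x)\text{ is a product of at most }C(f)\,k\text{ layers, for all }k\text{ and }x.
\end{equation}

\begin{lem}\label{L:strip}
Divide the plane into open horizontal strips $S_j$ of height $\e$. Let $\{\f_t\}$ be a small isotopy in $\cD$ supported in $\bigcup S_j$. If $\f=\f_1$ changes abscissas by at most $\delta$, then $N(\f)\leq16\e\delta$.
\end{lem}

\begin{proof}
Let $x$ be admissible for $\f$ and put $y=\f(x)$. We may assume that $x$ lies in $\bigcup S_j$ and has distinct ordinates. Translate each $S_j$ horizontally by $2j$, so that the sets $\D\cap S_j$ acquire disjoint projections to the $a$-axis. This motion defines braids $c_x$ and $c_y$ for the two configurations. Conjugating $\f_t$ by these translations gives
$$\g(\f;x)=c_y^{-1}\,\b\,c_x=(c_y^{-1}c_x)(c_x^{-1}\b c_x),$$
where $\b$ consists of the braids $\g(\f;x\cap S_j)$ placed side by side.

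A vertical band of width $\delta$ contains at most $(\e\delta+o(1))k$ points of $x\cap S_j$, uniformly in the band. We apply Lemma \ref{L:slide} in all strips in parallel and obtain $|\b|_k\leq16(\e\delta+o(1))k$.

The braid $c_y^{-1}c_x$ is represented by a motion from $x$ to $y$ which keeps every point in its strip and preserves the order of the abscissas within each strip. Such configurations form a convex set. So we may instead move the $l$-th point of $x\cap S_j$ to the $l$-th point of $y\cap S_j$, first horizontally and then vertically. These two sets have the same cardinality, and both equidistribute in the convex set $\D\cap S_j$. Thus all horizontal displacements are $o(1)$, uniformly. By Lemma \ref{L:slide}, $|c_y^{-1}c_x|_k=o(k)$.
\end{proof}

Fix smooth $1$-periodic functions $\chi^1,\chi^2\geq0$ with sum $1$, such that $\chi^1$ vanishes near $\B Z$ and $\chi^2$ vanishes near $\B Z+\frac12$. Let $H$ generate the isotopy $\{f_t\}$ from $\Id$ to $f$. For $\nu=1,2$ put $H^\nu_t:=\chi^\nu(b/\e)H_t$. The horizontal component of the vector field of $H_t^\nu$ is at most
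$$C\e^{-1}\max|H_t|+\max|\nabla H_t|,$$
with a universal constant $C$.

Divide $[0,1]$ into $n$ equal intervals. The flow of $H$ over one such interval $I$ equals $\f^1\f^2e$, where $\f^\nu$ is the flow of $H^\nu$ over $I$ and $e$ moves points by $O(n^{-2})$. For large $n$ all three maps are ends of small isotopies. Lemma \ref{L:strip} gives
$$N(\f^\nu)\leq C\int_I\big(\max|H_t|+\e\max|\nabla H_t|\big)dt .$$
Applied with a single strip containing $\D$, it also gives $N(e)=O(n^{-2})$. Here the implied constants depend only on $H$ and $\e$. Summing over the intervals, we get
$$N(f)\leq C\int_0^1\big(\max|H_t|+\e\max|\nabla H_t|\big)dt+O(n^{-1}).$$
Let $n\to\infty$, then let $\e\to0$, and take the infimum over $H$.
\qed

\subsection{Proof of Theorem \ref{T:L1}}

Write $\mathcal L(H):=\int_0^1\!\int|\nabla H_t|\,\o\,dt$. We cut the flow along curves on which $H$ is small on average. Then we move the pieces into disjoint squares and run them in parallel. The second operation is a version of Sikorav's trick \cite{Si}. We iterate both through all scales.

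\begin{lem}\label{L:trunc}
Let $H$ be a Hamiltonian, let $\Gamma$ be a compact set and let $\eta>0$. There is a Hamiltonian $H'$ which vanishes near $\Gamma$ and wherever $H$ vanishes, such that $|\nabla H'|\leq|\nabla H|$ and
$$\int_0^1\max|H_t-H'_t|\,dt\leq2\int_0^1\max_\Gamma|H_t|\,dt+\eta .$$
\end{lem}

\begin{proof}
Take a smooth function $\xi$ with $\xi=0$ on $[-1,1]$, $0\leq\xi'\leq1$ and $|\xi(s)-s|\leq2$. Take a smooth $c(t)$ with $0<c(t)-\max_\Gamma|H_t|\leq\eta/2$. Put $H'_t:=c(t)\,\xi(H_t/c(t))$.
\end{proof}

For an open Euclidean square $Q$, let $\|\cdot\|_Q$ denote Hofer's norm computed with Hamiltonians compactly supported in $Q$.

\begin{lem}\label{L:square}
Let $Q$ have side $r$. Let $H$ be compactly supported in $Q$, with $\mathcal L(H)\leq\ell$. Then its time-one map satisfies $\|f\|_Q\leq C(r^2+\ell/r)$, where $C$ is universal.
\end{lem}

\begin{proof}
We may assume $\ell>0$. Consider the translates of a grid of mesh $r/10$. On any line, $\max|H_t|$ is at most the integral of $|\nabla H_t|$ along that line. Averaging over the translates, we find a grid $\Gamma$ with
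$$\int_0^1\max_\Gamma|H_t|\,dt\leq20\ell/r .$$
Apply Lemma \ref{L:trunc}. At a Hofer cost of at most $41\ell/r$, we replace $f$ by a product of at most $121$ maps, supported in the cells of $Q\setminus\Gamma$. The sum of the values of $\mathcal L$ on their Hamiltonians is at most $\ell$.

Subdivide time separately in each cell, into intervals on which $\mathcal L\leq\ell/100$. This writes the product as $g_1\cdots g_n$ with $n\leq100+121<300$. The Hamiltonian of each $g_i$ is supported in a compact rectangle in $Q$ with sides less than $r/10$.

Divide $Q$ into $100$ equal open squares. Split $g_1,\ldots,g_n$ into three consecutive groups of at most $100$ factors. Within each group, assign distinct squares $Q_i$ to the factors. There is $\psi_i$ which translates the rectangle of $g_i$ into $Q_i$ and satisfies $\|\psi_i\|_Q\leq Cr^2$. It is generated by a cut-off affine function. Replace each $g_i$ by $g_i':=\psi_ig_i\psi_i^{-1}$, at a total cost of at most $Cr^2$. Factors in the same group now have disjoint supports, so
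$$\|f\|_Q\leq C(r^2+\ell/r)+3\max_i\|g_i'\|_{Q_i}.$$

Each $g'_i$ satisfies the hypothesis of the lemma with $r/10$ and $\ell/100$ in place of $r$ and $\ell$, so we can iterate. None of our operations increases $\Lambda:=\int\max|\nabla H_t|\,dt$. A Hamiltonian supported in a square of side $s$ satisfies $\int\max|H_t|\,dt\leq s\Lambda$. After $m$ iterations we therefore obtain
$$
\|f\|_Q\leq C\sum_{j=0}^{m-1}3^j\Big(\frac{r^2}{100^j}+\frac{\ell}{10^jr}\Big)+\frac{3^m}{10^m}\,r\Lambda .
$$
Let $m\to\infty$.
\end{proof}

Now let $H$ generate $f\in\Ham(\Sigma)$ and put $\ell=\mathcal L(H)>0$. If $\Sigma$ has boundary, embed it in a closed connected Riemannian surface and extend $H$ by zero. Fix a small $r_0$, depending only on the surface, and let $r\leq r_0$.

Choose a maximal $r$-separated set $\{p_i\}$ in the closed surface. The balls $B(p_i,2r)$ have bounded overlap. By the coarea formula there is $s\in(r,2r)$ such that
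$$\int_0^1\sum_i\int_{\partial B(p_i,s)}|\nabla H_t|\;dt\leq C\ell/r .$$
The balls $B(p_i,s)$ cover the surface. If two of them meet, then so do their boundaries, because the radii are equal and small. Hence $\Gamma:=\bigcup_i\partial B(p_i,s)$ is connected.

If $\Sigma$ has boundary, then $H$ vanishes at some point of $\Gamma$. If $\Sigma$ is closed, we achieve this by subtracting a function of $t$. In both cases $\int_0^1\max_\Gamma|H_t|\,dt\leq C\ell/r$. By Lemma \ref{L:trunc}, $f$ is within Hofer distance $C\ell/r$ of a product of commuting maps $f_i$, where $f_i$ is generated by a Hamiltonian supported in $B(p_i,s)\cap\operatorname{int}\Sigma$ with $\mathcal L\leq\ell$.

Fix a finite atlas of area-preserving charts on $\Sigma$, with values in the plane or the half-plane and with bounded distortion. Each set $B(p_i,s)\cap\operatorname{int}\Sigma$ lies in an open coordinate square of side $Cr$ contained in $\operatorname{int}\Sigma$. These squares split into at most $C$ families of pairwise disjoint squares. Lemma \ref{L:square} now gives
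$$\|f\|_H\leq C(r^2+\ell/r).$$
Take $r=\min\{r_0,\ell^{1/3}\}$ and then the infimum over $H$.
\qed

\subsection{Proof of Theorem \ref{T:qm}}

Let $\Psi$ be a Hofer-continuous homogeneous quasi-morphism on $\Ham(\Sigma)$. It is bounded on a ball about $\Id$. Subdividing paths gives $|\Psi(f)|\leq C(\|f\|_H+1)$. By bi-invariance $\B d_H(f^m,g^m)\leq m\,\B d_H(f,g)$, so homogeneity yields
$$|\Psi(f)-\Psi(g)|\leq C\,\B d_H(f,g).$$
Thus $\Psi$ extends to a Lipschitz homogeneous quasi-morphism on the completion, with the same defect.

Theorem \ref{T:L1} and H\"older's inequality give $|\Psi(f)|\leq C(\|f\|_p+1)$. Applying this to $f^m$ and letting $m\to\infty$ proves the second corollary.

\textbf{1.} Let $\Psi$ be Hofer-continuous on $\cD$ and put $q_k:=\Psi\circ\rho_k$. Then $D_{q_k}\leq D_\Psi$, and $|q_k(\b)|\leq C|\b|_k/k$ by Theorem \ref{T:real}.

Let $x^k$ consist of the first $k$ terms of a sequence of independent uniform random points. By Theorem \ref{T:real}, $q_k(\g(f;x^k))\to\Psi(f)$ almost surely. These random variables are uniformly bounded by \eqref{eq:uniform}. Hence $\Phi_{q_k}(f)\to\Psi(f)$ for every $f$. Since
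$$\big|\widetilde\Phi_{q_k}(f)-\Phi_{q_k}(f^m)/m\big|\leq D_\Psi/m$$
for all $k$ and $m$, we also have $\widetilde\Phi_{q_k}(f)\to\Psi(f)$.

Conversely, let $q_k$ be as in the statement. Theorem \ref{T:metric}, \eqref{eq:uniform} and Fatou's lemma give $\limsup|\Phi_{q_k}(f)|\leq C\|f\|_H$. So $|\Psi(f)|\leq C(\|f\|_H+1)$, and $\Psi$ is Hofer-Lipschitz by the argument above.

\textbf{2.} We first note that the integrals defining $\Phi_q$ on the sphere exist. Let $\iota$ be a rotation exchanging $0$ and $\infty$. By fragmentation, $\cD$ and $\iota$ generate $\Ham(\B S^2)$. The function $\g(\iota;\cdot)$ is locally constant on a semialgebraic set of full measure, so it takes finitely many values. By \eqref{eq:cocycle} and \eqref{eq:uniform}, $q(\g(f;\cdot))$ is essentially bounded for every $f$.

Let $\Psi$ be Hofer-continuous on $\Ham(\B S^2)$. The inclusion $\cD\to\Ham(\B S^2)$ is Lipschitz, so we may regard $E$ and $\rho_k$ as homomorphisms to the completion of $\Ham(\B S^2)$. Put $q'_k:=\Psi\circ\rho_k$. We correct $q'_k$ so that it descends to $\B B_k(\B S^2)$.

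By \eqref{eq:model} the form $\lambda$ extends smoothly over $\infty$. So the maps $E_t$ are defined for diffeomorphisms of the sphere, and Lemma \ref{L:kernel} holds, with the same proof, for isotopies of $\B S^2$ relative to a neighborhood of $z$.

Let $T_i\in\cD_z$ be a Dehn twist in a tiny round annulus about $z_i$. In polar coordinates about $z_i$ it rotates the circles by the angle $2\pi\zeta(A_i)$, where $\zeta$ is monotone with total variation $1$. For $T=T_1\cdots T_k$, formula \eqref{eq:model} gives $dh_T=(A_i-\frac1k)\,d\zeta$ on the $i$-th annulus, and $h_T=0$ outside the discs bounded by these annuli. Thus $\sup|h_T|\leq\frac1k$, and $\|E(T)\|_H\leq C/k$ by \eqref{eq:main}. The elements $E(T_i)$ commute and are permuted transitively under conjugation by $\rho_k(\B B_k)$. Hence
$$|\Psi(E(T_1))|=\tfrac1k|\Psi(E(T))|\leq Ck^{-2}.$$

The kernel $\mathcal N$ of $\B B_k\to\B B_k(\B S^2)$ is normally generated by
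$$R=\s_1\cdots\s_{k-1}\s_{k-1}\cdots\s_1 ,$$
see \cite{Bir}. The rigid representative $\f_R$ is the product of the Dehn twist about a curve enclosing all of $z$, the inverse twist about a curve enclosing $z\setminus\{z_1\}$, and the inverse twist about $z_1$. On the sphere the first curve is trivial and the second is parallel to the third. So $\rho_k(R)=E(T_1)^{\pm2}$. It follows that $\rho_k(\mathcal N)$ is abelian, and that $q_k'$ is a homomorphism on $\mathcal N$.

Let $\operatorname{lk}\colon\B B_k\to\B Z$ be the exponent sum, and set
$$q_k:=q'_k-c_k\operatorname{lk},\qquad c_k:=\frac{q_k'(R)}{2k-2}=O(k^{-3}).$$
Then $q_k$ vanishes on $\mathcal N$. So it descends to a homogeneous quasi-morphism on $\B B_k(\B S^2)$ with $D_{q_k}\leq D_\Psi$. For $f\in\cD$, \eqref{eq:uniform} gives $|\operatorname{lk}(\g(f;x))|\leq C(f)k^2$, so the correction tends to zero. By part \textbf{1}, $\widetilde\Phi_{q_k}\to\Psi$ on $\cD$, and hence on all conjugates of $\cD$.

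Finally, every $f\in\Ham(\B S^2)$ is a product of two elements conjugate into $\cD$. Indeed, cut off its Hamiltonian near the trajectory of one point. The resulting map is supported in a proper closed subset, and the remaining factor is the identity near that point. Since $\widetilde\Phi_{q_k}$ has defect at most $2D_\Psi$, we get
$$\limsup_{k\to\infty}\big|\widetilde\Phi_{q_k}(f)-\Psi(f)\big|\leq3D_\Psi$$
for every $f$. Applying this to $f^m$ and dividing by $m$ completes the proof.
\qed

\end{document}
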